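# RECURSIVE STRONG APPROXIMATION OF RANDOM WALKS

Claude

*Autonomous unpublished manuscript*

The Komlós–Major–Tusnády construction couples a random walk with a Gaussian one at the optimal rate, but it uses the future of the walk. We determine the accuracy that is possible when each step of the approximating walk must be produced before the next observation arrives. If the two step laws have $p$ moments and first differ in the $k$th, then the rate $o(n^{1/p})$ is attainable if and only if $p<(k-2)2^k+2$. With enough moments, the best almost sure exponent is thus $1/10$ for a skewed walk and $1/34$ for the simple random walk, whereas known methods give $1/4$. For high moments of the error the exponents are $1/6$ and $1/18$. Up to logarithms, all these rates are attained by a recursion with memory of order $O(1)$. Improved error bounds for path-dependent optimal stopping follow.

**1. Introduction.** Let $X_1,X_2,\ldots$ be i.i.d. with law $\mu$, mean $0$, variance $1$ and a finite moment of order $p>2$. Komlós, Major and Tusnády (1975, 1976) and Major (1976) constructed i.i.d. standard normal variables $Y_i$ such that

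$$(1)\qquad R_n:=\sum_{i=1}^n(X_i-Y_i)=o(n^{1/p})\quad\text{almost surely}.$$

Under an exponential moment the error is $O(\log n)$. See Chatterjee (2012) for another approach, Götze and Zaitsev (2009) for random vectors, and Berkes, Liu and Wu (2014) for stationary processes.

The Komlós–Major–Tusnády (KMT) construction first matches the sums over a long interval and then subdivides the interval. Hence $Y_i$ depends on observations far beyond time $i$. The coupling cannot be computed as the data arrive, and a stopping rule for one walk cannot be applied to the other.

Let $\nu$ be a second law. We call $(X_i,Y_i)_{i\ge1}$ a *causal coupling of $\mu$ to $\nu$* if the $X_i$ are i.i.d. with law $\mu$, the $Y_i$ are i.i.d. with law $\nu$, and

$$(2)\qquad X_{i+1}\text{ is independent of }\mathcal H_i=\sigma(X_t,Y_t:t\le i)\quad\text{for all } i.$$

This holds when $Y_i$ is computed from $X_1,\ldots,X_i$ and independent random numbers. For the general theory of such couplings see Lassalle (2018) and Backhoff et al. (2017).

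Existing methods give causal couplings with error $n^{1/4}$, up to logarithms. For example, one may apply KMT on blocks of length $l$ and release the output one block late, at a cost of about $\sqrt{n/l}+\sqrt l$. Blockwise constructions appear in Merlevède and Rio (2012) and in Bartl et al. (2025), whose adapted distance permits a small look-ahead. The Skorokhod embedding also leads to the exponent $1/4$. It underlies the error bounds for optimal stopping of Lamberton and Rogers (2000) and Kifer (2006). To our knowledge, it has not been known whether causality is compatible with an exponent below $1/4$, or even with the logarithmic KMT bound.

We settle both questions. Suppose that the moments of $\mu$ and $\nu$ first differ at order $k\ge3$, and put

$$(3)\qquad d_k=(k-2)2^k+2,\qquad \bar d_k=(k-2)2^{k-1}+2.$$

When all moments are finite, the optimal exponent is $1/d_k$ almost surely and in probability. It is $1/\bar d_k$ in $\mathcal L^r$ for $r\ge 2k-2$.

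Our starting point is the way in which Wu (2009) made the batched means estimate of a time-average variance constant recursive. He fixes blocks of increasing length on the time axis, without reference to the sample size. He then stores only a few accumulators and the sum of the observations since the current block began. We use the same scheme for the running sum of $X_i-Y_i$, and let that sum steer the choice of the next $Y_i$. The new ingredients are accumulators that keep the law of $(Y_i)$ exact, and a matching lower bound.

Section 2 describes the algorithms and Section 3 gives their rates and the lower bounds. Section 4 discusses cost and tuning. Optimal stopping and linear processes are treated in Section 5. The Appendix contains the proofs.

Throughout, $X\sim\mu$ and $Y\sim\nu$ have mean $0$ and variance $1$, and neither need be Gaussian. Write $\mu_j=\mathbb EX^j$, $\nu_j=\mathbb EY^j$, $\|\xi\|_r=(\mathbb E|\xi|^r)^{1/r}$ and $R_n^*=\max_{i\le n}|R_i|$. Our basic assumption is that, for an integer $k\ge3$ and a real $p>k-1$,

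$$(4)\qquad \mathbb E|X|^p+\mathbb E|Y|^p<\infty\quad\text{and}\quad\mu_j=\nu_j\ \text{ for } j<k.$$

Constants $C$ may change between occurrences. They depend only on $\mu,\nu,k,p$, the moment order $r$ under study and the density $\phi$ chosen below.

**2. Recursive couplings.** Divide time into the blocks $\{2^m,\ldots,2^{m+1}-1\}$, $m\ge0$. The algorithm restarts with fresh random numbers in each block, so it suffices to describe one block. Put $N=2^m$ and relabel its times as $1,\ldots,N$. We always take $m$ large. In the finitely many remaining blocks the $Y_i$ are drawn independently of the $X_i$.

Given a scale $u=u_m$ and a random initial value $W_0$, the running sum is

$$(5)\qquad W_i=W_0+u^{-1}\sum_{t=1}^i(X_t-Y_t).$$

2.1. *A sampling rule.* We prescribe the conditional law of $W_i$ given $Y_1,\ldots,Y_i$ and realize it by Bayes' formula. This device is familiar from the intertwining constructions of Rogers and Pitman (1981) and Diaconis and Fill (1990). We also allow the coupling to be abandoned with a small probability. The indicator $I_i$ records that this has not happened by time $i$.

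Let $q_i(x)=q_i(y_1,\ldots,y_i;x)\ge0$, $0\le i\le N$, be measurable functions with masses $w_i=\int q_i(x)\,dx$. When $y_1,\ldots,y_{i-1}$ are fixed and $y_i=y$, write $q_i^y$ and $w_i^y$. Put

$$\mathcal Kq(x)=\mathbb Eq(x-X/u),\qquad \bar q_i(x)=\int q_i^y(x-y/u)\,\nu(dy).$$

We require

$$(6)\qquad w_i\le1\quad(0\le i\le N),\qquad \bar q_i\le\mathcal Kq_{i-1}\quad(1\le i\le N).$$

ALGORITHM 1. With probability $w_0$, set $I_0=1$ and draw $W_0$ from $q_0/w_0$. Otherwise set $I_0=W_0=0$. When $X_i$ arrives:

1. Let $V=W_{i-1}+X_i/u$.
2. If $I_{i-1}=1$, set $I_i=1$ with probability $\bar q_i(V)/\mathcal Kq_{i-1}(V)$. In all other cases set $I_i=0$.
3. If $I_i=1$, draw $Y_i$ from the law proportional to $q_i^y(V-y/u)\,\nu(dy)$. If $I_i=0$, draw it from the law proportional to $(1-w_i^y)\,\nu(dy)$.
4. Let $W_i=V-Y_i/u$.

Output: $Y_i$.

PROPOSITION 1. *Under (6), Algorithm 1 gives a causal coupling of $\mu$ to $\nu$, and*

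$$(7)\qquad \mathbb P(I_i=1,\ W_i\in dx\mid Y_1,\ldots,Y_i)=q_i(Y_1,\ldots,Y_i;x)\,dx.$$

2.2. *A finite-dimensional recursion.* It remains to find solutions of (6) that stay concentrated and lose little mass. Let $\bar p=\lfloor p\rfloor$, $J=2k(\bar p+1)$ and $\mathsf D=-d/dx$. For a smooth probability density $\phi$ and $\theta=(\theta_0,\ldots,\theta_J)$, define

$$(8)\qquad f_\theta=\sum_{j=0}^J\theta_j\mathsf D^j\phi.$$

For both densities used below, $\int f_\theta=\theta_0$. Let

$$\zeta(y)=u^{-1}\{y-\mathbb E(Y\mid |Y|\le u)\}\mathbf 1_{|y|\le u}.$$

Then $\mathbb E\zeta(Y)=0$, $|\zeta|\le2$ and $\mathbb E\zeta(Y)^2\le u^{-2}$. Put

$$\alpha_l=\frac{\mathbb E(X^l\mathbf 1_{|X|\le u})}{l!\,u^l},\qquad \beta_l=\frac{\mathbb E(Y^l\mathbf 1_{|Y|\le u})}{l!\,u^l},\qquad \gamma_l=\frac{\mathbb E(\zeta(Y)Y^l)}{l!\,u^l},$$

and form the polynomials

$$\alpha(z)=\sum_{l=0}^{\bar p}\alpha_lz^l,\quad \beta(z)=\sum_{l=0}^{\bar p}\beta_lz^l,\quad \gamma(z)=\sum_{l=1}^{\bar p-1}\gamma_lz^l,\quad \Delta(z)=\sum_{l=k}^{\bar p}(\alpha_l-\beta_l)z^l.$$

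The accumulators evolve by $\theta(i)=\Psi(\theta(i-1),Y_i)$, where

$$(9)\qquad \Psi_j(\theta,y)=(1-\lambda_j)\theta_j+c_j(\theta)\zeta(y),\qquad 0\le j\le J.$$

Here $\lambda_0=0$, and $c_j(\theta)$ is the coefficient of $z^j$ in

$$(10)\qquad \frac{\Delta(z)\Theta(z)+\beta(z)\Lambda(z)}{\gamma(z)},\qquad\text{where } \Theta(z)=\sum_{j=0}^J\theta_jz^j,\quad \Lambda(z)=\sum_{j=1}^J\lambda_j\theta_jz^j.$$

The numerator vanishes at $0$ and $\gamma_1=\mathbb E\zeta(Y)^2\sim u^{-2}$, so (10) is a power series.

To specify the damping rates $\lambda_j$, let $L=m^2$ and let $b$ be a parameter. We assume

$$(11)\qquad L\le u^{1/2},\qquad u^{-1/2}\le b\le1.$$

With $h_j=u^{-\lfloor j/k\rfloor/2}$, define

$$(12)\qquad s_j=u^{2-k}h_{j+1-k}\quad(k-1\le j\le J),\qquad s_{j-1}=Ls_j^2/b\quad(1\le j\le k-1),$$

$$(13)\qquad r_j=\min(b,h_j),\qquad \lambda_j=s_{j-1}/(u^2r_j)\quad(1\le j\le J).$$

We use two versions of the recursion.

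- *Version A* uses (13) and starts at $\theta(0)=(1-1/L,0,\ldots,0)$.
- *Version B* replaces $\lambda_1$ by $0$ and starts at $\theta(0)=(1,0,\ldots,0)$.

In both versions put

$$\mathcal B=\{\theta:1-2/L\le\theta_0\le1,\ |\theta_j|\le r_j\text{ for }1\le j\le J\}$$

and $\Omega_i=\{|Y_t|\le u\text{ and }\theta(t)\in\mathcal B\text{ for }1\le t\le i\}$.

ALGORITHM 2. Take $\phi(x)=1/(\pi\cosh x)$ and $\eta=C_0u^{-p}$. At stage $i$ of block $m$, keep $(m,i,W_i,I_i,\theta(i),\mathbf 1_{\Omega_i})$. When the next observation arrives:

1. Carry out steps 1–4 of Algorithm 1 for the family
$$(14)\qquad q_i=(1+\eta)^{-i}f_{\theta(i)}\mathbf 1_{\Omega_i}.$$
2. Update $\theta$ by (9), and update $\mathbf 1_{\Omega}$.
3. If the block is complete, increase $m$ by $1$ and restart.

PROPOSITION 2. *Assume (4) and (11). If $b$ is a sufficiently small constant and $C_0$ a sufficiently large one, then for large $m$ the functions (14) are nonnegative and satisfy (6) and $q_i\le C\phi$.*

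Algorithm 2 is always run with such $b$ and $C_0$.

**3. Approximation rates.**

3.1. *Almost sure rates.*

THEOREM 1. *Assume (4).*

(i) *If $p<d_k$, there is a causal coupling of $\mu$ to $\nu$ with $R_n^*=o(n^{1/p})$ almost surely.*

(ii) *Let $d=\min(p,d_k)$. Version A of Algorithm 2 with $u_m=2^{m/d}m^2$ gives*
$$R_n^*=O\big(n^{1/d}(\log n)^3\big)\quad\text{almost surely}.$$

Part (i) uses Algorithm 1 and the recursion (9) with a compactly supported $\phi$. That coupling is causal, but we do not claim bounded memory for it.

3.2. *Moment rates.* Version A abandons a block with a probability that is summable but only logarithmically small. This is too large for moment bounds, and Version B is designed for them.

THEOREM 2. *Assume that (4) holds for every $p>k-1$, and let $r\ge1$. Version B of Algorithm 2, with $u_m=2^{m/\bar d_k}m^2$ and $p$ sufficiently large, gives*
$$\|R_n^*\|_r=O\big(n^{1/\bar d_k}(\log n)^3\big).$$

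3.3. *Lower bounds.* The next result applies to all causal couplings. They may use unlimited memory and may depend on the horizon $n$.

THEOREM 3. *Assume (4) with $p=d_k$, and let $\mu_k\ne\nu_k$.*

(i) *For each $\delta\in(0,1)$, all $n\ge n_0(\delta)$ and every causal coupling,*
$$\mathbb P(R_n^*\le\delta n^{1/d_k})\le C\delta.$$

(ii) *For all large $n$ and every causal coupling,*
$$\max_{i\le n}\|R_i\|_{2k-2}\ge C^{-1}n^{1/\bar d_k}.$$

Theorems 1(i) and 3(i) combine into an exact criterion.

COROLLARY 1. *Let $\mu$ and $\nu$ have finite moments of order $p>2$. If their moments first differ at an order $k\le p$, then a causal coupling satisfying (1) exists if and only if $p<d_k$. If no moment of order at most $p$ differs, such a coupling always exists.*

For the last assertion take $k=\lceil p\rceil$ in Theorem 1(i).

REMARK 1. Let one of the two laws be standard normal. For $2<p<10$, causality costs nothing in (1). When all moments are finite, the optimal exponents are as follows, whichever walk is observed.

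| Other step law | $k$ | Almost surely | In $\mathcal L^r$, $r\ge2k-2$ |
|---|---|---|---|
| Skewed, e.g., centered Poisson | 3 | $1/10$ | $1/6$ |
| $\pm1$ with equal probabilities | 4 | $1/34$ | $1/18$ |
| $0,\pm\sqrt3$ with probabilities $\frac23,\frac16,\frac16$ | 6 | $1/258$ | $1/130$ |

The normal law is determined by its moments. Hence no non-Gaussian law with an exponential moment has a causal Gaussian coupling with logarithmic error.

REMARK 2. We have not determined the correct logarithmic factors in Theorems 1(ii) and 2. For $1\le r<2k-2$, our results only place the optimal $\mathcal L^r$ exponent between $1/d_k$ and $1/\bar d_k$.

**4. Implementation issues.** Algorithm 2 stores $J+6$ numbers, together with the finitely many constants of the current block. A step takes a bounded number of arithmetic operations, function evaluations, one-dimensional integrals and random draws. For finitely supported laws the integrals are finite sums. The final sample size need not be known. If $\nu$ is normal, inserting independent Brownian bridges gives a Brownian motion whose path on $[0,n]$ is available at time $n$.

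The choice of $u$ has a simple informal explanation, in which we ignore $b$ and $L$. By (10), the mismatch of the $k$th moments forces a noise coefficient $c_{k-1}$ of order $u^{2-k}$. A coordinate with noise coefficient $s_j$ stays bounded only if it is damped at a rate of about $s_j^2/u^2$. Again by (10), this damping creates a noise coefficient of order $s_j^2$ in coordinate $j-1$. The amplitude is therefore squared at each stage.

The mass $\theta_0$ cannot be damped, so $Ns_0^2/u^2$ must be small. This means that $u^{d_k}$ must exceed $N$. Version B keeps the mass fixed and stops one stage earlier, which gives $\bar d_k$. The proof of Theorem 3 shows that every causal coupling obeys the same chain of inequalities.

**5. Applications.**

5.1. *Optimal stopping.* Let $\Pi:[0,1]\times C[0,1]\to\mathbb R$ be a payoff such that

$$(15)\qquad |\Pi(t,w)-\Pi(s,w')|\le Ke^{K(\|w\|_\infty+\|w'\|_\infty)}\Big(|t-s|^{1/2}+\sup_v|w(v\wedge t)-w'(v\wedge s)|\Big).$$

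The payoff may depend on the whole past, for instance through the running maximum or the integral of a Black–Scholes price. Let $X^{(n)}$ be the polygonal line through the points $(i/n,(X_1+\cdots+X_i)/\sqrt n)$ and let $\mathbb B$ be a standard Brownian motion. Define

$$v_n(\mu)=\sup_{T\le n}\mathbb E\Pi(T/n,X^{(n)}),\qquad v=\sup_{T\le1}\mathbb E\Pi(T,\mathbb B),$$

where $T$ ranges over the stopping times of the walk and of $\mathbb B$, respectively.

COROLLARY 2. *Assume (15) and $\mathbb Ee^{tX}<\infty$ for all real $t$. If the first $k-1$ moments of $\mu$ are those of $N(0,1)$, where $k\ge3$, then*
$$|v_n(\mu)-v|=O\big(n^{1/\bar d_k-1/2}(\log n)^3\big).$$

Up to logarithms, the error is at most $n^{-1/3}$ in general and $n^{-4/9}$ for the symmetric binomial tree. For Lipschitz path-dependent payoffs on binomial trees, Kifer (2006) obtained $n^{-1/4}(\log n)^{3/4}$. His result also covers two-player stopping games, which ours does not. The principle that causal couplings control stopping values is known; see Acciaio, Backhoff-Veraguas and Zalashko (2020). We do not claim that the rate in Corollary 2 is optimal.

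5.2. *Linear processes.* Extend $(X_i)$ to a two-sided i.i.d. sequence and let $Z_i=\sum_{j\ge0}a_jX_{i-j}$, where $\sum_jj|a_j|<\infty$ and $\sigma=\sum_ja_j\ne0$. The time-average variance constant of $(Z_i)$ is $\sigma^2$. As in Phillips and Solo (1992),

$$Z_i=\sigma X_i+\tilde Z_{i-1}-\tilde Z_i,\qquad\text{where } \tilde Z_i=\sum_{j\ge0}\Big(\sum_{l>j}a_l\Big)X_{i-j}.$$

The $\tilde Z_i$ are identically distributed and lie in $\mathcal L^p$, so $\tilde Z_n=o(n^{1/p})$ almost surely. Thus $\sum_{i\le n}(Z_i-\sigma Y_i)=\sigma R_n+o(n^{1/p})$. The criterion of Corollary 1 therefore also decides when $(Z_i)$ has a Gaussian approximation with error $o(n^{1/p})$ that is causal in the innovations.

## APPENDIX

**A.1. Proof of Proposition 1.** Formula (7) holds for $i=0$. Assume it for $i-1$ and condition throughout on $Y_1,\ldots,Y_{i-1}$. The variable $X_i$ is independent of everything generated earlier. This gives (2), and also

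$$\mathbb P(I_{i-1}=1,\ V\in dx)=\mathcal Kq_{i-1}(x)\,dx.$$

By step 2, $\mathbb P(I_i=1,V\in dx)=\bar q_i(x)\,dx$. By steps 3 and 4,

$$(16)\qquad \mathbb P(I_i=1,\ Y_i\in dy,\ W_i\in dx)=q_i^y(x)\,\nu(dy)\,dx.$$

It follows that $\mathbb P(I_i=0)=\int(1-w_i^y)\,\nu(dy)$. This is the normalizing constant of the second law in step 3, so

$$\mathbb P(I_i=0,\ Y_i\in dy)=(1-w_i^y)\,\nu(dy).$$

Adding the integral of (16) over $x$ shows that the conditional law of $Y_i$ is $\nu$. Then (16) gives (7). The same formulas show that a zero denominator is met with probability zero. Outputs of different blocks are independent, so their concatenation is a causal coupling. □

**A.2. Two lemmas on the recursion.** In this section we assume (4) and (11) and take $m$ large. Constants do not depend on $b$, $u$ or $m$. Put

$$\tau=\tau(u)=\sum_{\xi\in\{X,Y\}}\mathbb E\min(|\xi/u|^{k-1},|\xi/u|^{\bar p+1}).$$

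Since $k-1<p<\bar p+1$,

$$(17)\qquad C^{-1}u^{-\bar p-1}\le\tau(u)\le Cu^{-p},\qquad \sum_m2^m\tau(a2^{m/p})<\infty\quad\text{for all }a>0.$$

For the last claim, split the sum at $2^{m/p}=z$ to see that, for $z\ge0$,
$$\sum_m2^m\min\{(z2^{-m/p})^{k-1},(z2^{-m/p})^{\bar p+1}\}\le Cz^p.$$

Solving (12) gives

$$(18)\qquad s_j=(b/L)(Lu^{2-k}/b)^{2^{k-1-j}},\qquad0\le j\le k-1.$$

By (11), $Lu^{2-k}/b\le1$. So $s_{j-1}\le s_j\le b/L=r_j/L$ for $1\le j<k$. For $j\ge k$ we have $r_j=h_j$ and
$$u^{-1/2}s_{j-1}\le s_j\le s_{j-1}=u^{5/2-k}r_j\le r_j/L.$$
Together with (12), this shows that for all $1\le j\le J$,

$$(19)\qquad s_{j-1}\le us_j,\qquad \max(s_{j-1},s_j)\le r_j/L,\qquad Ls_j^2\le s_{j-1}r_j.$$

In particular $0\le\lambda_j\le1$. Define

$$\mathcal B'=\{\theta:1/2\le\theta_0\le2,\ |\theta_j|\le2b\text{ for }j\ge1\},\qquad \Phi(x)=\max_{0\le j\le J+\bar p+1}\ \sup_{|t|\le1}|\phi^{(j)}(x+t)|.$$

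LEMMA 1. *Let $\theta\in\mathcal B$ and let $\phi$ have $J+\bar p+1$ continuous derivatives. The following hold in both versions.*

(i) *$|c_j(\theta)|\le Cs_j$ for $0\le j\le J$, and $\Psi(\theta,y)\in\mathcal B'$ for all $y$.*

(ii) *The functions*
$$F(x)=\mathbb E[f_{\Psi(\theta,Y)}(x-Y/u)\mathbf 1_{|Y|\le u}],\qquad G(x)=\mathbb E[f_\theta(x-X/u)\mathbf 1_{|X|\le u}]$$
*satisfy $|F-G|\le C\tau\Phi$.*

PROOF. (i) The coefficients of $z^l$ in $\alpha$, $\beta$ and $\Delta$ are $O(u^{-l})$. Also $\gamma(z)=u^{-2}z\,\tilde\gamma(z/u)$, where the polynomial $\tilde\gamma$ has bounded coefficients and $\tilde\gamma(0)\ge1/2$. Hence the coefficient of $z^l$ in $z/\gamma(z)$ is $O(u^{2-l})$ for $l\le J+1$. By (10),

$$|c_j|\le C\sum_{0\le l\le j+1-k}u^{2-(j+1-l)}|\theta_l|+C\sum_{1\le l\le\min(j+1,J)}u^{2-(j+1-l)}\lambda_l|\theta_l|.$$

The first sum is empty for $j<k-1$. Otherwise its terms are at most $u^{2-k}h_{j+1-k}=s_j$, because $|\theta_l|\le h_l$ and $h_l\le uh_{l+1}$. In the second sum, $u^2\lambda_l|\theta_l|\le s_{l-1}\le u^{j+1-l}s_j$ by (13) and (19). Thus $|c_j|\le Cs_j$.

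By (19), $|c_0\zeta|\le C/L$ and $|c_j\zeta|\le Cr_j/L$ for $j\ge1$. The second claim follows for large $m$.

(ii) Write $\Gamma(z)=\sum_{j\le J}c_jz^j$, so that
$$f_{\Psi(\theta,y)}=(\Theta-\Lambda)(\mathsf D)\phi+\zeta(y)\Gamma(\mathsf D)\phi.$$
Apply Taylor's formula in the shift. Expand $f_\theta$ and the first term above to order $\bar p$, and the second term to order $\bar p-1$.

The first two expected remainders are $O(\tau\Phi)$ by the definition of $\tau$. Since $\mathbb EY=0$, we have $|\beta_1|\le\tau$. Therefore
$$\mathbb E(|\zeta(Y)||Y/u|^{\bar p})\le\tau+|\beta_1|/\beta_0\le C\tau,$$
and the third expected remainder is $O(\tau\Phi)$ too. Using $\mathbb E\zeta(Y)=0$, we obtain

$$F-G=[\beta(\Theta-\Lambda)+\gamma\Gamma-\alpha\Theta](\mathsf D)\phi+O(\tau\Phi).$$

For $l<k$, the equality $\mu_l=\nu_l$ gives $|\alpha_l-\beta_l|\le\tau$. So the bracket may be replaced by $\gamma\Gamma-\Delta\Theta-\beta\Lambda$.

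This polynomial has degree at most $J+\bar p$, and by (10) it has no terms of degree $J$ or less. Its coefficient of $z^i$ is a bounded number of products of size $O(u^{-l}h_{i-l})=O(h_i)$. For $i>J$ we have $h_i\le h_J=u^{-\bar p-1}\le C\tau$. This proves (ii). □

LEMMA 2. *Let $Y_1,\ldots,Y_N$ be i.i.d. with law $\nu$. In Version A,*

$$(20)\qquad \mathbb P(\Omega_N^c)\le N\tau+CNe^{-L/C}+CN(L/b)^{2^k}u^{-d_k}.$$

*In Version B, $\theta_0(i)=1$ for all $i$. If moreover $N(L/b)^{2^{k-1}}\le u^{\bar d_k}$, then (20) holds without its last term.*

PROOF. First, $\mathbb P(\max_{i\le N}|Y_i|>u)\le N\tau$. Let $T$ be the first time at which $\theta(i)\notin\mathcal B$. For $j\ge1$ and $i\le T$,

$$(21)\qquad \theta_j(i)=\sum_{t=1}^i(1-\lambda_j)^{i-t}c_j(\theta(t-1))\mathbf 1_{t\le T}\,\zeta(Y_t).$$

For fixed $i$, the right side is a sum of martingale differences. By Lemma 1 and (19), they are bounded by $Cr_j/L$. If $\lambda_j$ is given by (13), their conditional variances add up to at most

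$$\frac{Cs_j^2}{u^2\lambda_j}=\frac{Cs_j^2r_j}{s_{j-1}}\le\frac{Cr_j^2}{L}.$$

For $j=1$ in Version B, (18) and the hypothesis give the same bound:

$$CNu^{-2}s_1^2=C(b/L)^2N(L/b)^{2^{k-1}}u^{-\bar d_k}\le Cr_1^2/L.$$

We now use the inequality of Freedman (1975). If martingale differences are bounded by $a$ and their conditional variances add up to at most $v$, then their sum exceeds $x$ in absolute value with probability at most $2\exp\{-x^2/(2v+2ax)\}$. So the right side of (21) exceeds $r_j$ in absolute value with probability at most $2e^{-L/C}$. Summing over $i\le N$ and $1\le j\le J$ gives the second term of (20).

It remains to consider $\theta_0$. By (10), $c_0=\beta_0\lambda_1\theta_1/\gamma_1$, which vanishes in Version B. In Version A, $\theta_0(i\wedge T)$ is a martingale started at the midpoint of $[1-2/L,1]$. By Doob's inequality and (18), it leaves this interval by time $N$ with probability at most
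$$CL^2Nu^{-2}s_0^2\le CN(L/b)^{2^k}u^{-d_k}.\qquad\square$$

**A.3. Proof of Proposition 2.** Each derivative of $\phi=1/(\pi\cosh)$ is $\phi$ times a polynomial in $\tanh$. Also $e^{-1}\le\phi(x+t)/\phi(x)\le e$ for $|t|\le1$. Hence $\Phi\le C\phi$. For a small constant $b$ it follows that $\phi/4\le f_\theta\le C\phi$ on $\mathcal B'$, which contains $\mathcal B$. Thus $0\le q_i\le C\phi$ and
$$w_i=(1+\eta)^{-i}\theta_0(i)\mathbf 1_{\Omega_i}\le1.$$

Off $\Omega_{i-1}$ we have $\bar q_i=0$. On $\Omega_{i-1}$, apply Lemma 1 with $\theta=\theta(i-1)$. Since $G\ge\phi/C$, (17) gives $F\le(1+\eta)G$ when $C_0$ is large. The functions $f_\theta$ and $f_{\Psi(\theta,y)}$ are positive, so

$$\bar q_i\le(1+\eta)^{-i}F\le(1+\eta)^{-(i-1)}G\le\mathcal Kq_{i-1}.\qquad\square$$

**A.4. Proof of Theorem 1.** Let $E_m=u\max_{i\le N}|W_i-W_0|$ be the largest error within block $m$. Then

$$(22)\qquad R_n^*\le\sum_{m\le\log_2n}E_m.$$

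We begin with (ii). By (7) and Proposition 2, $\mathbb P(I_i=1,|W_i|>t)\le Ce^{-t}$. As $I_i$ is nonincreasing,

$$(23)\qquad \mathbb P(E_m>2ut)\le1-\mathbb Ew_N+CNe^{-t}.$$

In Version A,
$$1-\mathbb Ew_N\le N\eta+2/L+\mathbb P(\Omega_N^c).$$
Take $u=N^{1/d}L$. Then $N\eta+N\tau\le CL^{-p}$, and the last term of (20) is at most $CL^{2^k-d_k}\le CL^{-2}$. With $t=m$ in (23) we get $\mathbb P(E_m>2um)\le Cm^{-2}$. The Borel–Cantelli lemma and (22) prove (ii).

For (i), choose $\iota\in(0,1/2]$ with $2^k\iota<d_k-p$. Fix $a>0$ and use Version A with $u=aN^{1/p}$ and $b=u^{-\iota}$. Then (11) holds for large $m$, and the last term of (20) decays geometrically in $m$. Let $\phi$ be proportional to $(1-x^2)_+^M$, where

$$M>J+\bar p+1,\qquad \iota(M-J)/J\ge\bar p+1.$$

We first bound the negative part of $f_\theta$. We have $|\phi^{(j)}(x)|\le C(1-x^2)_+^{M-j}$. So for $\theta\in\mathcal B'$, the function $f_\theta$ can be negative only where $|x|<1$ and $(1-x^2)^J\le Cb$. At such points $|f_\theta|\le Cb^{(M-J)/J}\le C\tau$. Hence $\int f_\theta^-\le\eta':=C\tau$ on $\mathcal B'$.

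Define
$$g_i=(1+\eta')^{-1}f_{\theta(i)}^+\mathbf 1_{\Omega_i}.$$
These functions vanish outside $[-1,1]$ and have mass at most $1$. On $\Omega_i$ the mass is at least $1-2/L-\eta'$. Define $\bar g_i$ from $g_i$ as $\bar q_i$ was defined from $q_i$. On $\Omega_{i-1}$, with $\theta=\theta(i-1)$,

$$(1+\eta')\bar g_i\le F+\mathbb E[f^-_{\Psi(\theta,Y)}(\cdot-Y/u)\mathbf 1_{|Y|\le u}],\qquad(1+\eta')\mathcal Kg_{i-1}\ge G.$$

Off $\Omega_{i-1}$, $\bar g_i=0$. Since $\Phi$ is integrable, Lemma 1 gives

$$(24)\qquad \int(\bar g_i-\mathcal Kg_{i-1})_+\le C\tau.$$

We now trim $(g_i)$ to an exact solution of (6). Let $q_0=g_0$ and

$$q_i^y(x-y/u)=g_i^y(x-y/u)\min\{1,\mathcal Kq_{i-1}(x)/\bar g_i(x)\},$$

where the minimum is read as $1$ if $\bar g_i(x)=0$. Then $0\le q_i\le g_i$ and $\bar q_i=\min(\bar g_i,\mathcal Kq_{i-1})$, so (6) holds. By (24),

$$\iint(g_i^y-q_i^y)\,dx\,\nu(dy)=\int(\bar g_i-\mathcal Kq_{i-1})_+\le C\tau+\int(g_{i-1}-q_{i-1}).$$

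Thus $\mathbb E\int(g_N-q_N)\le CN\tau$.

Run Algorithm 1 with these $q_i$. By (7), on $\{I_N=1\}$ all the $W_i$ lie in $[-1,1]$ almost surely. Therefore

$$\mathbb P(E_m>2a2^{m/p})\le1-\mathbb Ew_N\le CN\tau+2/L+\mathbb P(\Omega_N^c).$$

By (17) and (20), this bound is summable in $m$ for each fixed $a$. Choose $m_1<m_2<\cdots$ so that, for $a=1/l$, the construction is valid for $m\ge m_l$ and the bounds over these $m$ add up to at most $2^{-l}$. Use $a=1/l$ in the blocks $m_l\le m<m_{l+1}$. The Borel–Cantelli lemma gives $E_m=o(2^{m/p})$ almost surely, and (i) follows from (22). □

**A.5. Proof of Theorem 2.** Here $u=N^{1/\bar d_k}L$ and $b$ is constant. Since $\bar d_k\ge2^{k-1}+2$, the condition of Lemma 2 for Version B holds for large $m$. Take $p\ge(2r+1)\bar d_k$. As $\theta_0(i)=1$,

$$1-\mathbb Ew_N\le N\eta+\mathbb P(\Omega_N^c)\le CN^{-2r}.$$

By (23) with $t=(2r+1)m$, we have $\mathbb P(E_m>2ut)\le CN^{-2r}$. Minkowski's inequality gives $\|E_m\|_{2r}\le CN$. So, by the Cauchy–Schwarz inequality,

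$$\|E_m\|_r\le2ut+\|E_m\|_{2r}\,\mathbb P(E_m>2ut)^{1/(2r)}\le C2^{m/\bar d_k}m^3.$$

Summing in (22) completes the proof. □

**A.6. Proof of Theorem 3.** Time is no longer divided into blocks, and $u$ and $I_i$ are defined afresh. Let $\mathcal G_i=\sigma(Y_1,\ldots,Y_i)$ and $\kappa=\mu_k-\nu_k$.

(i) Let $u=\delta n^{1/d_k}$ and $I_i=\mathbf 1\{R_i^*\le u\}$, with $I_0=1$. Since $\mathbb E|X|^{d_k}<\infty$, we have $\mathbb E\max_{i\le n}|X_i|^{d_k}=o(n)$. Hence, for $n\ge n_0(\delta)$,

$$u\ge1,\qquad\Big\|\max_{i\le n}|X_i|\Big\|_k\le u,\qquad \rho:=u^2/n\le1.$$

For $0\le j\le k$ put $M_j(i)=\mathbb E(R_i^jI_i\mid\mathcal G_i)$, so that $|M_j(i)|\le u^j$. Write its Doob decomposition as

$$M_j(i)=M_j(i-1)+A_j(i)+D_j(i),$$

where $A_j(i)$ is $\mathcal G_{i-1}$-measurable and $\mathbb E(D_j(i)\mid\mathcal G_{i-1})=0$. Let

$$U_j=\sum_{l=0}^j\sum_{i=1}^n\mathbb ED_l(i)^2,\qquad U_{-1}=0.$$

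We first bound the drifts $A_j$ by the martingale parts of lower order. Since $R_i+Y_i=R_{i-1}+X_i$,

$$(R_i+Y_i)^jI_i=(R_{i-1}+X_i)^jI_{i-1}-(R_{i-1}+X_i)^j(I_{i-1}-I_i).$$

Let $K_j(i)=\mathbb E[(R_{i-1}+X_i)^j(I_{i-1}-I_i)\mid\mathcal G_{i-1}]$. The sequence $I_i$ drops at most once, so

$$\sum_{i=1}^n\mathbb E|K_j(i)|\le\mathbb E\Big(u+\max_{i\le n}|X_i|\Big)^j\le(2u)^j.$$

Condition the identity on $\mathcal G_{i-1}$. On the left, use that $Y_i$ is $\mathcal G_i$-measurable and independent of $\mathcal G_{i-1}$. On the right, use (2). We obtain

$$\sum_{l=0}^j\binom jl\Big\{\nu_l[M_{j-l}(i-1)+A_{j-l}(i)]+\mathbb E(D_{j-l}(i)Y_i^l\mid\mathcal G_{i-1})\Big\}=\sum_{l=0}^j\binom jl\mu_lM_{j-l}(i-1)-K_j(i).$$

The moments of order below $k$ cancel, leaving

$$(25)\qquad A_j(i)=\kappa M_0(i-1)\mathbf 1_{j=k}-K_j(i)-\sum_{l=1}^j\binom jl\Big\{\nu_lA_{j-l}(i)+\mathbb E(D_{j-l}(i)Y_i^l\mid\mathcal G_{i-1})\Big\}.$$

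As $d_k\ge2k$, we have $\nu_{2k}<\infty$. So the conditional expectation in (25) has $\mathcal L^2$ norm at most $C\|D_{j-l}(i)\|_2$. Induction on $j$ and the Cauchy–Schwarz inequality give

$$(26)\qquad \sum_{i=1}^n\mathbb E\big|A_j(i)-\kappa M_0(i-1)\mathbf 1_{j=k}\big|\le C\big(\sqrt{nU_{j-1}}+u^j\big),\qquad0\le j\le k.$$

Next we bound each martingale part by the drift of the same order. By orthogonality,
$$\mathbb EM_j(i)^2=\mathbb E[M_j(i-1)+A_j(i)]^2+\mathbb ED_j(i)^2.$$
Summing over $i$ yields

$$(27)\qquad \sum_{i=1}^n\mathbb ED_j(i)^2\le\mathbb EM_j(n)^2+2\sum_{i=1}^n\mathbb E|M_j(i-1)A_j(i)|.$$

From (26), (27) and $|M_j|\le u^j$,

$$(28)\qquad U_j\le U_{j-1}+C\big(u^{2j}+u^j\sqrt{nU_{j-1}}\big),\qquad0\le j\le k-1.$$

Put $t_j=U_j/(nu^{2j-2})$. Then $t_0\le C\rho$ and $t_j\le t_{j-1}+C(\rho+\sqrt{t_{j-1}})$. Since $\rho\le1$, it follows that $t_j\le C\rho^{2^{-j}}$.

Finally, $|\sum_i\mathbb EA_k(i)|=|\mathbb EM_k(n)|\le u^k$, and $\mathbb EM_0(i-1)\ge\mathbb P(I_n=1)$. So (26) with $j=k$ gives

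$$(29)\qquad |\kappa|\,\mathbb P(I_n=1)\le\frac Cn\big(\sqrt{nU_{k-1}}+u^k\big)=Cu^{k-2}\big(\sqrt{t_{k-1}}+\rho\big).$$

The right side is at most
$$Cu^{k-2}\rho^{2^{-k}}=C(u^{d_k}/n)^{2^{-k}}=C\delta^{d_k2^{-k}}\le C\delta.$$

(ii) Now take $I_i\equiv1$ and $u=\max(1,\max_{i\le n}\|R_i\|_{2k-2})$. We may assume $\rho=u^2/n\le1$, since otherwise the claim holds. Then $K_j=0$, $M_0=1$ and $U_0=0$. Also $\|M_j(i)\|_2\le u^j$ for $j<k$, and $|\mathbb EM_k(n)|\le u^k$.

Relations (25) and (26) hold as before, and so does (27) for $j<k$. Because $K_j=0$, induction in (25) also gives
$$\sum_{i=1}^n\|A_j(i)\|_2\le C\sqrt{nU_{j-1}},\qquad j<k.$$
Applying the Cauchy–Schwarz inequality in (27), we recover (28).

This time $t_0=0$, so $t_1\le C\rho$ and $t_j\le C\rho^{2^{1-j}}$ for $1\le j<k$. By (29),

$$|\kappa|\le Cu^{k-2}\rho^{2^{1-k}}=C(u^{\bar d_k}/n)^{2^{1-k}}.$$

Hence $u\ge C^{-1}n^{1/\bar d_k}$, which proves (ii) for large $n$. □

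**A.7. Proof of Corollary 2.** Constants may now depend on $K$. Suppose that $(X_i)$ is adapted to a filtration $(\mathcal H_i)$ and that $X_{i+1}$ is independent of $\mathcal H_i$. By backward induction, the Snell envelope of $\Pi(i/n,X^{(n)})$ for this filtration is the same as for the natural one. So stopping times of $(\mathcal H_i)$ cannot improve on $v_n(\mu)$.

Let $\nu=N(0,1)$ and take the coupling of Theorem 2 with $r=2$. By Doob's inequality, every exponential moment of $\|X^{(n)}\|_\infty$ and $\|Y^{(n)}\|_\infty$ is bounded in $n$. A stopping time $T$ of $(Y_i)$ is a stopping time of $(\mathcal H_i)$. Hence (15) and the Cauchy–Schwarz inequality give

$$\mathbb E\Pi(T/n,Y^{(n)})\le\mathbb E\Pi(T/n,X^{(n)})+Cn^{-1/2}\|R_n^*\|_2\le v_n(\mu)+Cn^{1/\bar d_k-1/2}(\log n)^3.$$

Theorem 2 also applies with $\mu$ and $\nu$ interchanged. So $|v_n(\mu)-v_n(\nu)|$ obeys the asserted bound.

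To compare $v_n(\nu)$ with $v$, realize the Gaussian walk as the values of $\mathbb B$ on the grid $\{i/n\}$. Stopping times of this walk, divided by $n$, are Brownian stopping times. Conversely, if $T$ is a Brownian stopping time, then $\lceil nT\rceil$ is a stopping time of the Brownian filtration sampled on the grid, to which the first paragraph applies. The modulus of continuity of $\mathbb B$ at scale $1/n$ has $\mathcal L^2$ norm $O(\sqrt{\log n/n})$. By (15), $|v_n(\nu)-v|=O(\sqrt{\log n/n})$, and the corollary follows. □
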